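\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Viana maps with recurrent critical points]
{Invariant measures for Viana maps\\ with recurrent critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an interval map with summable critical orbits, weakly forced
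by an expanding circle map, has two positive Lyapunov exponents and finitely
many ergodic absolutely continuous invariant probabilities, and that this
persists under perturbation. Besides summability we need only domination and
nonresonance conditions, which the classical examples satisfy. This extends
Viana's construction from preperiodic parameters to almost every nonregular
quadratic parameter. There the invariant density is unique and converges in
$L^1$ to that of the quadratic map as the forcing vanishes.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
The basic examples of robust nonuniform expansion with critical points in
dimension two are the skew products
\begin{equation}\label{F}
F_\eps(\theta,x)=\bigl(b\theta,\ f(x)+\eps\phi(\theta)\bigr),
\qquad (\theta,x)\in M=\TT\times I,
\end{equation}
where $\TT=\RR/\ZZ$, $I$ is a compact interval and $b\ge2$ is an integer.
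Viana \cite{Via} took $b\ge16$, $\phi(\theta)=\sin2\pi\theta$ and a quadratic
map $f$ with strictly preperiodic critical point. He showed that, for small
$\eps>0$, every map near $F_\eps$ has two positive Lyapunov exponents almost
everywhere. Only countably many quadratic maps are of this kind, whereas a
set of positive measure of them have an absolutely continuous invariant
probability (\emph{acip}) \cite{Jak}. The problem addressed here is whether
Viana's conclusion holds for the typical map in this larger set.

\subsubsection{Preperiodic critical points}
Alves \cite{Alv} constructed acips for Viana's maps, and Alves and Viana
\cite{AV} proved uniqueness and continuous dependence on the map; see
\cite{ABV,Gou,Li} for further ergodic properties. Buzzi, Sester and Tsujii
\cite{BST} reached every $b\ge2$, and Huang and Shen \cite{HS} every
nonconstant analytic $\phi$. The base has been replaced by
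$\beta$-transformations \cite{Sch}, by Misiurewicz--Thurston maps \cite{GS}
and by Benedicks--Carleson maps \cite{Gao}. As far as we know, the critical
point of the \emph{fibre} map is nonrecurrent in all versions of the
construction. Tsujii's theory of generic partially hyperbolic surface
endomorphisms \cite{Tsu} has no such restriction, but it does not decide the
sign of the central exponent.

\subsubsection{Recurrent critical points}
Much more is known when the forcing is replaced by independent noise with
absolutely continuous transition probabilities. Strong stochastic stability
was proved by Baladi and Viana \cite{BV} under exponential growth and slow
recurrence, and by Shen \cite{She} under the condition $(\star)$ below; see
also \cite{Ji} for contracting Lorenz maps. Shen's expansion estimates hold
for arbitrary pseudo-orbits, and we shall use them. They reduce the problem
to controlling how deeply orbits enter the $\sqrt\eps$-neighbourhood of the
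critical set.

For independent noise this control comes from the transition densities. In
\eqref{F} there are none: each iterate reveals one digit of $\theta$, and the
values $\phi(b^n\theta)$ are dependent. Nor can we follow a preperiodic
critical orbit with uniform constants, as Viana does. Under $(\star)$ the
expansion gained between two returns tends to infinity as $\eps\to0$, but
no rate is available. We therefore need a bound on the mean loss at a return
which does not depend on $\eps$ at all. That is the main new estimate of the
paper, Lemma \ref{depth}.

\subsection{Statement of results}
Let $\mathcal F$ be the class of triples $(f,b,\phi)$ which satisfy the
conditions of Sections \ref{C1}, \ref{C2} and \ref{C3}.

\begin{mainthm}
Let $(f,b,\phi)\in\mathcal F$. There is an integer $q\ge1$ such that, for
every sufficiently small $\eps>0$, the map $F_\eps$ has a $C^{q+2}$
neighbourhood $\cU_\eps$ with the following properties.
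\begin{enumerate}
\item There is $\lambda>0$ such that, for every $G\in\cU_\eps$ and Lebesgue
almost every $z\in M$,
\[
\liminf_{n\to\infty}\frac1n\log\|DG^n(z)^{-1}\|^{-1}\ge\lambda .
\]
\item Every $G\in\cU_\eps$ has finitely many ergodic acips, and the union of
their basins has full Lebesgue measure.
\item If $f$ has a unique acip, with density $\psi_f$, then every
$G\in\cU_\eps$ has a unique acip. Its density $\psi_G\in L^1(M)$ depends
continuously on $G$, and
\[
\lim_{\eps\to0}\int_M|\psi_{F_\eps}(\theta,x)-\psi_f(x)|\,d\theta\,dx=0 .
\]
\end{enumerate}
\end{mainthm}

The maps $G$ need not be skew products. We do not know of an earlier proof of
the limit in (3), even in the preperiodic case.

\subsubsection{Summable fibre map}\label{C1}
The map $f:I\to\operatorname{int}I$ is $C^\infty$ and all its periodic orbits
are hyperbolic repelling. Its critical set $\mathcal C$ is nonempty and lies
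in $\operatorname{int}I$. Every $c\in\mathcal C$ satisfies $D^2f(c)\ne0$ and
\begin{equation}\tag{$\star$}
\sum_{n\ge0}\frac1{|Df^n(f(c))|}<\infty .
\end{equation}
There is no separate assumption on the recurrence of critical orbits.

\subsubsection{Domination}\label{C2}
For some $m\ge1$ we have $\sup_I|Df^m|<b^m$.

\subsubsection{Nonresonant forcing}\label{C3}
The function $\phi:\TT\to\RR$ is real analytic, with Fourier coefficients
$\hat\phi$, and the entire functions
\[
\Phi_m(w)=\sum_{j\ge0}\hat\phi(mb^j)\,w^j,\qquad m\in\ZZ\setminus b\ZZ,
\]
have no common zero in $\{|w|<b\}$.

\begin{remark}
This excludes the functions $u(b\theta)-wu(\theta)+\mathrm{const}$ with
$|w|<b$, which are also the exceptional ones in the theory of Weierstrass
graphs \cite{RS}. The condition holds for $\sin2\pi\theta$ and every $b\ge2$,
because $\Phi_1$ is a nonzero constant. It holds for any nonconstant analytic
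$\phi$ once $b$ is large, because
$\sum_{j\ge1}b^j|\hat\phi(mb^j)|\to0$ as $b\to\infty$ for fixed $m\ne0$.
Domination is also automatic for large $b$.
\end{remark}

\subsubsection{The quadratic family}
Let $f_a(x)=a-x^2$ with $1<a<2$. Let $t_*\in(a,2)$ solve $t_*^2-t_*=a$, and
take $I=[-t,t]$ with $a<t<t_*$, so that $f_a(I)\subset\operatorname{int}I$.

\begin{cor}
Let $b\ge2$ and $\phi(\theta)=\sin2\pi\theta$. For Lebesgue almost every
$a\in(1,2)$ one of the following holds.
\begin{enumerate}
\item $f_a$ has a hyperbolic attracting cycle, and for small $\eps$ the map
$F_\eps$ contracts vertical vectors exponentially on a nonempty open set.
\item All the conclusions of the Main Theorem hold for $f_a$, including
those of item (3).
\end{enumerate}
\end{cor}

\begin{proof}
A hyperbolic attracting cycle has a trapping neighbourhood on which small
perturbations still contract, which gives the first case. By Avila and
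Moreira \cite{AM}, for almost every other $a$ the derivative along the
critical orbit grows exponentially. Then $(\star)$ holds, and all cycles are
repelling, since a nonrepelling one would attract the critical point. The
acip exists and is unique \cite{BRSS,BL}. Finally, in the metric
$|dx|/\sqrt{t_*^2-x^2}$ the norm of $Df_a(x)$ is
$2|x|/\sqrt{x^2+t_*-a}$. Its maximum on $I$ is less than $2$, so domination
holds for every $b\ge2$.
\end{proof}

\section{The main technical theorem}

\subsection{Notation}
Rescaling $\eps$, we assume $\sup|\phi|<1$. The constants $C,c>0$, and those
implicit in $\lesssim$ and $\approx$, depend only on $(f,b,\phi)$. In
particular they do not depend on $\eps$, which is always taken small.

For $G$ near $F_\eps$ and $z\in M$ put
\[
J_i=\frac{|\det DG(G^iz)|}{b},\qquad D_{i,n}=\prod_{j=i}^{n-1}J_j .
\]
The critical points of $f$ are nondegenerate, so $\det DG$ vanishes on a
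null set. Hence $J_i>0$ almost everywhere, and the transfer operator $\cL$ of
$G$ is defined on $L^1(M)$. A \emph{density} is a nonnegative function of
integral one.

An \emph{$\eps$-orbit} is a sequence in $I$ with $|x_{j+1}-f(x_j)|<\eps$.
For it we write $J_i=|Df(x_i)|$ and define $D_{i,n}$ as above; this agrees
with the notation for $G=F_\eps$. By domination and continuity there are
$R\in(1,b)$ and $C_1\ge1$ such that every $\eps$-orbit satisfies
\begin{equation}\label{dom}
D_{i,i+k}\le C_1R^k .
\end{equation}
Since $DF_\eps$ is triangular, it follows that
$\|DF_\eps^k\|\lesssim b^k$.

\subsection{Summable variation}
Ara\'ujo, Luzzatto and Viana \cite{ALV} constructed acips for interval maps
without Markov structure, long branches or uniformly bounded distortion.
They bound the variation of the inverse derivative by a sum along the orbit
which weighs closeness to the critical set against expansion, and then check
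summability. We follow this plan. The corresponding sum here is
\[
V_n^\eta=\sum_{i=0}^{n-1}\frac{e^{\eta(n-i)}}{J_i\,D_{i,n}},\qquad \eta\ge0 .
\]
The critical set now consists of curves, whose images may cross it, so the
sum can only be controlled in probability.

\begin{theorem}\label{tech}
Let $(f,b,\phi)\in\mathcal F$. For every small $\eps>0$ there are
$\lambda=\lambda(\eps)>0$ and a $C^{q+2}$ neighbourhood $\cU_\eps$ of
$F_\eps$, with $q$ independent of $\eps$, such that the following hold.
\begin{enumerate}
\item (Expansion) Every $G\in\cU_\eps$ satisfies
$\|DG^k\|\lesssim b^ke^{\lambda k}$ for all $k$, and
$\liminf_n\frac1n\log D_{0,n}\ge4\lambda$ almost everywhere.
\item (Summable variation) For every $\delta>0$ there is
$H=H(\delta,\eps)$ such that, for every $G\in\cU_\eps$ and every density $g$,
\[
\limsup_{n\to\infty}\int_{\{V_n^\lambda>H\}}g\le\delta .
\]
\item (Uniformity in $\eps$) For every $\delta>0$ there is $H=H(\delta)$
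such that, for all sufficiently small $\eps$, every acip $\mu$ of $F_\eps$
satisfies $\limsup_n\mu(V_n^0>H)\le\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
Besides the plan just described, we take from \cite{ALV} the notion of
generalized distortion, which suits orbits with different forcing. Binding
goes back to \cite{Jak,BC} and enters through Shen's theorem. Iterating
nearly horizontal curves and separating their branches is Viana's idea
\cite{Via}. Nonflatness of higher order comes from \cite{BST}, and its proof
by analyticity and compactness from \cite{HS}. Finite-time averages over
curves are used as an open condition in \cite{Dol}. The comparison of scales
in Lemma \ref{mass} is in the spirit of \cite{BRSS}.
\end{remark}

\subsection{Proof of the Main Theorem}
An invertible $2\times2$ matrix $L$ has $\|L^{-1}\|=\|L\|/|\det L|$. So item
(1) follows from Theorem \ref{tech}(1).

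In Section \ref{s:var} we find compact sets $\cK_H\subset L^1(M)$,
independent of $\eps$ and $G$, such that every density $g$ satisfies
\begin{equation}\label{compact}
\limsup_n\ \dist_{L^1}(\cL^ng,\cK_H)\le\limsup_n\int_{\{V_n^\eta>H\}}g .
\end{equation}
This holds for $G\in\cU_\eps$ with $\eta=\lambda$, and for $G=F_\eps$ with
$\eta=0$. By Theorem \ref{tech}(2), each sequence $(\cL^ng)_n$ is totally
bounded in $L^1$. So is the set of all invariant densities of all
$G\in\cU_\eps$.

Mutually singular densities are at distance $2$, so a family of mutually
singular acips of $G$ has bounded cardinality. A nonergodic acip splits into
two mutually singular ones. Hence there are finitely many ergodic acips, and
every acip is a convex combination of them. Let $E$ be the complement of the
union of their basins, so that $G^{-1}E=E$. If $E$ had positive measure, a
limit point of the Ces\`aro averages of $\cL^n1_E$ would give an acip carried
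by $E$. This contradicts Birkhoff's theorem and proves (2).

Now suppose that $f$ has a unique acip. Let $\eps_k\to0$ and let $\psi_k$ be
an invariant density of $F_{\eps_k}$. By \eqref{compact} and Theorem
\ref{tech}(3), the sequence $(\psi_k)$ is totally bounded. Any limit point
$\psi$ is invariant under $F_0$. Its $m$-th Fourier coefficient in $\theta$
is the image of its $mb^n$-th coefficient under the transfer operator of
$f^n$, and so vanishes for $m\ne0$ by the Riemann--Lebesgue lemma. Thus
$\psi$ depends only on $x$ and equals $\psi_f$. This proves the convergence
in (3). It also shows that, for small $\eps$, $F_\eps$ cannot have two
invariant densities at distance $2$, so its acip is unique.

Finally fix $\eps$. If $G_k\to G$ in $\cU_\eps$, any sequence of invariant
densities of the $G_k$ has a subsequence converging in $L^1$ to an invariant
density of $G$. Taking $G=F_\eps$ gives uniqueness on a smaller
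neighbourhood. Taking $G$ in that neighbourhood gives continuity. \qed

\section{Variation and distortion}\label{s:var}

The next lemma is our version of the variation estimate
\cite[Lemma 3.1]{ALV}. Fix a smooth function $\chi:[0,\infty]\to[0,1]$ equal
to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$.

\begin{lemma}\label{var}
Let $G$ be $C^2$ close to $F_\eps$. Suppose that
$\|DG^k\|\lesssim b^ke^{\eta k}$ for all $k$ and that
$\|(DG^n)^{-1}\|\to0$ almost everywhere. Let $H>0$, and let $g\ge0$ be $C^1$
with compact support in $\operatorname{int}M$. Then
$g_n=\cL^n\bigl(g\,\chi(V_n^\eta/H)\bigr)$ is $C^1$, and
\[
|\nabla g_n|\le CH\,\cL^ng+e_n,\qquad\text{where }\|e_n\|_1\to0 .
\]
\end{lemma}

\begin{proof}
Write $V=V_n^\eta$. Where $D_{0,n}>0$, let $\nabla_nu=Du\,(DG^n)^{-1}$ be
the gradient of $u$ with respect to the image point $G^nz$. The hypothesis
gives
\[
\|DG^{n-i}(G^iz)^{-1}\|\lesssim\frac{e^{\eta(n-i)}}{D_{i,n}} .
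\]
Therefore $\|(DG^n)^{-1}\|\lesssim V$ and
$\sum_{i<n}|\nabla_n\log J_i|\lesssim V$. Each term of $V$ is a constant
times a product of some of the $J_i$, with exponents $-1$ or $-2$. Hence
$|\nabla_nV|\lesssim V^2$.

Since $V\gtrsim1/D_{0,n}$, the function $u=g\chi(V/H)$ is $C^1$ with compact
support in the open set where $G^n$ is a local diffeomorphism. So $\cL^nu$ is
$C^1$, and differentiating along inverse branches gives
\[
\nabla\cL^nu=\cL^n\bigl(\nabla_nu-u\,\nabla_n\log D_{0,n}\bigr).
\]
On the support of $u$ we have $V\le2H$. The inequality follows, with
\[
e_n=\cL^n\bigl(|\nabla g|\,\|(DG^n)^{-1}\|\,1_{\{V\le2H\}}\bigr),
\]
and $\|e_n\|_1\to0$ by dominated convergence.
\end{proof}

Let $\cK_H$ be the $L^1$ closure of
$\{v\in C^1(M):\|v\|_1\le1,\ \|\nabla v\|_1\le CH+1\}$. It is compact by
Rellich's theorem. If $g$ is a density as in the lemma, then $g_n\in\cK_H$
for large $n$, and $\|\cL^ng-g_n\|_1\le\int_{\{V_n^\eta>H\}}g$. This proves
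\eqref{compact} for such $g$, and the general case follows by approximation
in $L^1$.

We also need the \emph{generalized distortion} of \cite{ALV}. For a finite
sequence of intervals $I_i\subset I$, not necessarily images of one another,
it is
\[
\mathcal D=\prod_i\frac{\sup_{I_i}|Df|}{\inf_{I_i}|Df|}.
\]
If $x_i\in I_i$ and $\Sigma=\sum_i|I_i|/|Df(x_i)|$ is smaller than a suitable
constant, then the boundedness of $D^2f$ gives
\begin{equation}\label{gendist}
\mathcal D\le e^{C\Sigma}.
\end{equation}

\section{Binding}

\subsection{Expansion between returns}
Fix a small $\delta_*>0$. For $c\in\mathcal C$, put
$d(x)=|f(x)-f(c)|^{1/2}$ on the component of $\{|f-f(c)|<\delta_*\}$ which
contains $c$. Put $d(x)=\delta_*^{1/2}$ elsewhere. Then $d$ is Lipschitz and
\[
d(x)\approx|Df(x)|\approx\dist(x,\mathcal C).
\]
Fix $c_0>0$ with $|Df|\ge c_0d$.

\begin{lemma}[Shen]\label{shen}
There are a constant $c_1\in(0,1)$ and functions $\Lambda(\rho)>0$ and
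$\kappa(\rho)\in(0,1]$, defined for small $\rho>0$, with
\[
\Lambda(\rho)\to\infty\quad\text{and}\quad
\frac{\log\kappa(\rho)}{\log\rho}\to0\qquad\text{as }\rho\to0,
\]
such that every $\eps$-orbit with $\eps\le\rho^2$ has the following
properties.
\begin{enumerate}
\item[(a)] If $m<n$, $d(x_m)<4\rho/3$, $d(x_n)<4\rho/3$, and $d(x_j)\ge\rho$
for $m<j<n$, then
\[
D_{m+1,n}\ge\Lambda(\rho)\,\rho^{-1}e^{\kappa(\rho)(n-m)} .
\]
\item[(b)] If $d(x_j)\ge\rho$ for $m\le j<n$, then
$D_{m,n}\ge c_1\rho\,e^{\kappa(\rho)(n-m)}$.
\end{enumerate}
\end{lemma}

This is Theorem 1 of \cite{She}, in the numbering of the arXiv version,
applied at noise level $\rho^2$ to translates of $f$. His critical
neighbourhood $\widetilde B(\rho^2)$ is $\{d<\rho\}$. In (a), $x_{m+1}$ is
within $4\rho^2$ of a critical value and $x_n\in\widetilde B(2\rho^2)$, as
his statement requires. We may assume that $\Lambda$ is nonincreasing.

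\subsection{Distortion between returns}
Shen also proves that first landings have small distortion. We derive the
form we need from Lemma \ref{shen}.

\begin{lemma}\label{landing}
There is a function $\zeta$, with $\zeta(\rho)\to0$ as $\rho\to0$, such that
the following holds for small $\rho$ and $\eps\le\rho^2$. If an $\eps$-orbit
has $d(x_i)\ge\rho$ for $m\le i<n$ and $d(x_n)<4\rho/3$, then
\[
\sum_{i=m}^{n-1}\frac1{d(x_i)D_{i,n}}\le\frac{\zeta(\rho)}{\rho}.
\]
\end{lemma}

\begin{proof}
Fix a small $\rho_0$ with $c_0\Lambda(\rho_0)\ge10$. For $\rho<\rho_0$ let
$s_k=(4/3)^k\rho$, and let $k_*$ be the least integer with
$s_{k_*}\ge\rho_0$. A time $i\in[m,n)$ has \emph{level} $k$, where
$0\le k<k_*$, if $s_k\le d(x_i)<s_{k+1}$. The remaining times are
\emph{outer}.

If $i$ has level $k$, let $\sigma(i)\le n$ be the first $j>i$ with
$d(x_j)<s_{k+1}$. Either $\sigma(i)=n$ or $\sigma(i)$ has level at most $k$.
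By Lemma \ref{shen}(a) at scale $s_k$,
\[
D_{i,\sigma(i)}\ge c_0\Lambda(s_k)\ge10 .
\]
The time $i$ is the last one before $\sigma(i)$ with $d(x_i)<s_{k+1}$, so it
is determined by $k$ and $\sigma(i)$. Consequently $i$ is determined by the
number of times each level occurs in the chain $i,\sigma(i),\sigma^2(i),\dots$
leading to $n$. Summing over these multiplicities gives
\begin{equation}\label{levels}
\sum_{i\text{ of level }k}\frac1{D_{i,n}}
\le\frac{(10/9)^{k+1}}{c_0\Lambda(s_k)} .
\end{equation}
Thus the times which have a level contribute at most
$C\rho^{-1}\sum_{k<k_*}(5/6)^k/\Lambda(s_k)$. This is $o(\rho^{-1})$ by
dominated convergence.

A maximal run of outer times is followed by a time $j$ which has a level or
equals $n$. By Lemma \ref{shen}(b) at scale $\rho_0$, the run contributes at
most $C/D_{j,n}$. By \eqref{levels}, all the runs together contribute at most
$C(10/9)^{k_*}$. This is $o(\rho^{-1})$ because
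$(4/3)^{k_*}\approx\rho^{-1}$.
\end{proof}

\section{Curves}

\subsection{The linear model}
Consider the compact space of pairs of sequences $(A_k)_{k\ge0}$ in $\RR$ and
$(\omega_k)_{k\ge1}$ in $\TT$ such that $A_0=1$, $|A_k|\le C_1R^k$ and
$b\omega_{k+1}=\omega_k$. To each pair associate the real analytic function
\[
T(u)=\sum_{k\ge1}b^{-k}A_{k-1}\,\phi'(\omega_k+u/b^k),\qquad u\in\RR .
\]

\begin{lemma}\label{model}
There are $q\ge1$ and $c>0$ such that every such function satisfies
\[
\max_{0\le l<q}|T^{(l)}(0)|\ge c
\quad\text{and}\quad
\max_{0\le l<q}|T^{(l)}(1)-T^{(l)}(0)|\ge c .
\]
\end{lemma}

\begin{proof}
The derivatives of $T$ depend continuously on the pair. By compactness and
analyticity it is enough to show that $T$ is never $1$-periodic, and so in
particular never identically zero.

The function $T$ is an absolutely convergent sum of exponentials. For
$m\notin b\ZZ$ and $k\ge1$, its coefficient at the noninteger frequency
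$m/b^k$ is
\[
2\pi i\,m\,b^{-k}e^{2\pi im\omega_k}\sum_{j\ge0}A_{k-1+j}\,\hat\phi(mb^j).
\]
Suppose that all these coefficients vanish. On the Banach algebra of power
series $\sum a_kw^k$ with $\sum|a_k|R^k<\infty$, consider the bounded
functional $\sum a_kw^k\mapsto\sum a_kA_k$. It vanishes on every
$w^k\Phi_m$, and hence on the ideal generated by the $\Phi_m$. The maximal
ideals of this algebra are given by the points of $\{|w|\le R\}$, so by
nonresonance that ideal contains $1$. This contradicts $A_0=1$.
\end{proof}

\subsection{Nonflatness}
Let $\cA$ be the set of $C^{q+1}$ functions $X_0:\RR\to I$ with
$|X_0^{(l)}|\le1$ for $1\le l\le q+1$. Lift $F_\eps$ to $\RR\times I$, and
for $X_0\in\cA$ write
\[
F_\eps^n(\theta,X_0(\theta))=(b^n\theta,x_n(\theta)),\qquad
X_n(t)=x_n(t/b^n).
\]
Put $\alpha=R/b$ and fix $n_0=n_0(\eps)$ with $\alpha^{n_0}\le\eps^2$.

\begin{lemma}\label{curves}
For $X_0\in\cA$, $n\ge n_0$ and $t\in\RR$ we have
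$|X_n^{(l)}(t)|\lesssim\eps$ for $1\le l\le q+1$, and
\[
\max_{1\le l\le q}|X_n^{(l)}(t)|\gtrsim\eps,\qquad
\max_{1\le l\le q}|X_n^{(l)}(t+1)-X_n^{(l)}(t)|\gtrsim\eps .
\]
\end{lemma}

\begin{proof}
Let $A_k(t)=\prod_{i=1}^kDf(X_{n-i}(t/b^i))$. For every $n$ the chain rule
gives
\begin{equation}\label{slope}
X_n'(t)=b^{-n}A_n(t)X_0'(t/b^n)
+\eps\sum_{k=1}^nb^{-k}A_{k-1}(t)\phi'(t/b^k).
\end{equation}
By \eqref{dom}, $|X_n'|\lesssim\eps+\alpha^n$. Suppose that this bound holds,
for all $n$, for the derivatives of orders $1,\dots,l$, where $l\le q$. Then
the derivatives of these orders of the $i$-th factor of $A_k$ are
$\lesssim b^{-i}(\eps+\alpha^{n-i})$. The sum of these bounds over $i$ is
$\lesssim\eps+\alpha^n$, since $b\alpha>1$. In Leibniz' formula the
undifferentiated factors form at most $l+1$ blocks, and \eqref{dom} applies
to each block. Hence
\[
|A_k^{(j)}|\lesssim R^k(\eps+\alpha^n),\qquad 1\le j\le l .
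\]
Differentiating \eqref{slope} now gives
$|X_n^{(l+1)}|\lesssim\eps+\alpha^n$. The upper bounds follow by induction.

Let $n\ge n_0$. The same estimates show that $u\mapsto X_n'(t+u)/\eps$ is
within $O(\eps)$, in $C^q([0,1])$, of the model function with
$\omega_k=t/b^k$, $A_k=A_k(t)$ for $k<n$, and $A_k=0$ for $k\ge n$. The lower
bounds follow from Lemma \ref{model}.
\end{proof}

We use the classical sublevel estimate in the following form. Suppose that,
on an interval of length at most $2$,
\begin{equation}\label{nonflat}
\max_{0\le l\le q}|u^{(l)}(t)|\gtrsim1
\quad\text{and}\quad
\max_{1\le l\le q+1}|u^{(l)}(t)|\lesssim1\qquad\text{for all }t.
\end{equation}
Then $\{|u|<\delta\}$ has measure $\lesssim\delta^{1/q}$. Indeed, the
interval splits into boundedly many pieces, on each of which one derivative
$u^{(l)}$ is bounded away from zero. If $l\ge1$, the sublevel set in that
piece has measure $\lesssim\delta^{1/l}$. If $l=0$, it is empty for small
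$\delta$.

For $n\ge n_0$, both $(X_n(t+1)-X_n(t))/\eps$ and $Df(X_n(t))/\eps$ satisfy
\eqref{nonflat}. For the second function, note that its $l$-th derivative is
$D^2f(X_n)X_n^{(l)}/\eps+O(\eps)$, and that $Df$ and $D^2f$ have no common
zero.

A \emph{cylinder of order $n$} is an interval $[kb^{-n},(k+1)b^{-n})$ with
$k\in\ZZ$. We write $\PP_n$ and $\EE_n$ for Lebesgue probability and
expectation conditioned on the cylinder of order $n$ which contains $\theta$.
For $n\ge n_0$ we have shown that
\begin{gather}
|x_n(\theta)-x_n(\theta')|\lesssim\eps b^n|\theta-\theta'|,\label{lip}\\
\PP_n\bigl(d(x_n)<\delta\eps\bigr)\lesssim\delta^{1/q}.\label{sub}
\end{gather}
Moreover, every unit interval contains a subinterval of definite length on
which $|X_n(t+1)-X_n(t)|\gtrsim\eps$. So there is an integer $\ell\ge2$,
independent of $\eps$, with the following property.
\begin{enumerate}
\item[(S)] Every cylinder $Q$ of order $j\ge n_0$ contains a cylinder $Q'$ of
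order $j+\ell$ such that $Q'+b^{-j-1}\subset Q$ and
$|x_{j+1}(\theta+b^{-j-1})-x_{j+1}(\theta)|\gtrsim\eps$ for all
$\theta\in Q'$.
\end{enumerate}

\section{Inducing}

Throughout this section $G=F_\eps$ and $X_0\in\cA$. From now on
$r=\sqrt\eps$. A time $n\ge n_0$ is a \emph{return} for $\theta$ if
$d(x_n)<5r/4$ at the left endpoint of the cylinder of order $n$ containing
$\theta$. By \eqref{lip},
\[
d(x_n)<4r/3\ \text{ at returns},\qquad
d(x_n)\ge6r/5\ \text{ at the other times }n\ge n_0 .
\]
We induce from one return to the next, with no condition on the size of
images in the fibre.

\subsection{The depth of a return}

\begin{lemma}\label{depth}
There is $\beta\in(0,1/2]$, independent of $\eps$, with the following
property. If $m$ is a return and $\tau\le\infty$ is the next one, then
\[
\PP_m\bigl(\tau<\infty,\ d(x_\tau)<\rho\bigr)\lesssim(\rho/r)^\beta
\qquad\text{for all }\rho>0 .
\]
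\end{lemma}

\begin{proof}
Fix a cylinder $Q$ of order $m$ on which $m$ is a return. For $\rho\le r/5$,
let $E(\rho)$ be the set of $\theta\in Q$ for which there is $n>m$ with
\[
d(x_n)<\rho\quad\text{and}\quad d(x_i)\ge6r/5-\rho\ \text{ for }m<i<n .
\]
This $n$ is necessarily the first time after $m$ with $d(x_n)<r$. The sets
$E(\rho)$ increase with $\rho$, and $E(\rho)$ contains the event in the
statement. We claim that there is a constant $K\ge2$ such that
\begin{equation}\label{doubling}
|E(\rho)|\le3b^\ell\,|E(K\rho)\setminus E(\rho)|
\qquad\text{for }r^{3/2}\le\rho\le\frac r{5K}.
\end{equation}
To prove it we change $\ell$ digits of $\theta$, at a position chosen so that
$x_n$ moves by a large but bounded multiple of $\rho$. We fix a large
constant $K_1$, then $K$, and then take $\eps$ small. The implicit constants
in Steps 1--3 do not depend on $K_1$. Let $B=\max(2,\sup|Df|)$, let
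$\theta\in E(\rho)$, and let $n$ be as above.

\smallskip
\emph{Step 1: the position of the digits.}
For $j\ge m$, let $W_j$ be the value of $D_{m+1,j+\ell}$ at the left endpoint
of the cylinder of order $j$ containing $\theta$. If $j\le n-\ell$, then
\eqref{lip} and \eqref{gendist}, with $\Sigma\lesssim\eps/r$, give
\begin{equation}\label{W}
\tfrac12\le W_j/D_{m+1,j+\ell}(\theta)\le2 .
\end{equation}
Define the integer $k$ by
\begin{equation}\label{k}
2^k\le\frac{\eps D_{m+1,n}}{K_1\rho}<2^{k+1},
\end{equation}
and let $j\ge m$ be the first time with $W_j\ge2^k$. Lemma \ref{shen}(a)
gives $\eps D_{m+1,n}\ge\Lambda(r)r$, so $2^k>B^\ell$ for small $\eps$. Also
$2^k\le D_{m+1,n}/2$, since $\rho\ge\eps$. Hence $n-\ell>m$ and
$W_m<2^k\le W_{n-\ell}$, so that $m<j\le n-\ell$.

Put $p=j+\ell$. By \eqref{W} and the minimality of $j$, we have
$D_{m+1,i}<2^{k+1}$ for $m<i<p$; when $i<m+\ell$ this follows from
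$B^\ell<2^k$ instead. We also have $D_{m+1,p}\ge2^{k-1}$. Since $|Df|\le B$,
it follows that $B^{-\ell}2^{k-1}\le D_{m+1,i}\le B2^{k+1}$ for $j<i\le p$.
Therefore
\begin{equation}\label{effect}
\eps D_{i,n}\approx K_1\rho\qquad\text{for }j<i\le p .
\end{equation}

\smallskip
\emph{Step 2: every change stays in $E(K\rho)$.}
Call $\theta'$ a \emph{variant} of $\theta$ if it lies in the same cylinder
of order $j$ and $\theta'-\theta\in b^{-p}\ZZ$. Write $x_i'=x_i(\theta')$. By
\eqref{lip} there is a constant $C_2$ with $|x_i'-x_i|\le C_2\eps b^{i-p}$
for $m<i\le p$. From time $p$ on, the two orbits receive the same forcing.

Let $I_i$ be the closed ball in $I$ about $x_i$ of radius $C_2\eps b^{i-p}$
for $m<i\le p$, and of radius $2C_2\eps D_{p,i}$ for $p<i\le n$. By Lemma
\ref{landing}, \eqref{effect} and $\rho\ge r^{3/2}$,
\begin{equation}\label{tube}
\sum_{m<i<n}\frac{|I_i|}{d(x_i)}
\lesssim\frac\eps r+\eps D_{p,n}\frac{\zeta(r)}r
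\lesssim\bigl(r^{1/2}+K_1\zeta(r)\bigr)\frac\rho r .
\end{equation}
For small $\eps$ the generalized distortion of $(I_i)_{m<i<n}$ is thus at
most $2$. By induction and the mean value theorem, $x_i'\in I_i$ for all
$m<i\le n$. In particular
\begin{equation}\label{same}
\tfrac12\le D_{m+1,n}(\theta')/D_{m+1,n}(\theta)\le2 .
\end{equation}
Since $d$ is Lipschitz, \eqref{tube} gives $d(x_i')\ge6r/5-2\rho$ for
$m<i<n$. Also $|x_n'-x_n|\lesssim K_1\rho$, so $d(x_n')<K\rho$ if $K$ is a
large enough multiple of $K_1$. Thus every variant lies in $E(K\rho)$, with
the same $n$.

\smallskip
\emph{Step 3: some change leaves $E(\rho)$.}
The cylinder $Q'$ given by (S) contains a variant $\theta^0$, and
$\theta^1=\theta^0+b^{-j-1}$ is also a variant. Their orbits receive the same
forcing from time $j+1$ on, and both stay in the intervals $I_i$. By (S),
the distortion bound and \eqref{effect},
\[
|x_n(\theta^1)-x_n(\theta^0)|\gtrsim\eps D_{j+1,n}\gtrsim K_1\rho .
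\]
Both points are near the same critical point, and the component of
$\{d<\rho\}$ there has length $\lesssim\rho$. If $K_1$ is large, at least one
of them has $d\ge\rho$. Let $\Psi(\theta)$ be the first of
$\theta^0,\theta^1$ with this property. Then
$\Psi(\theta)\in E(K\rho)\setminus E(\rho)$.

\smallskip
\emph{Step 4: counting preimages.}
The point $\theta'=\Psi(\theta)$ determines $n$. By \eqref{k} and
\eqref{same} it leaves at most three possibilities for $k$. Given $k$, it
determines $j$, because $W_m,\dots,W_j$ take the same values at $\theta$ and
$\theta'$. Given $j$, there are $b^\ell$ possibilities for $\theta$. So
$\Psi$ is at most $3b^\ell$-to-one. It is a translation on each of countably
many Borel pieces, and \eqref{doubling} follows.

\smallskip
Iterating \eqref{doubling} gives $\beta_1>0$ with
$\PP_m(E(\rho))\lesssim(\rho/r)^{\beta_1}$ for $r^{3/2}\le\rho\le r/5$. For
$r^3\le\rho\le r^{3/2}$, monotonicity gives the bound
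$Cr^{\beta_1/2}\le C(\rho/r)^{\beta_1/4}$. For $\rho\le r^3$, note that
$\{\tau=n\}$ is a union of cylinders of order $n$. So \eqref{sub} bounds the
probability in the statement by $C(\rho/r^2)^{1/q}\le C(\rho/r)^{1/(2q)}$.
For $\rho>r/5$ there is nothing to prove.
\end{proof}

\subsection{Expansion in the mean}

\begin{lemma}\label{mean}
There is an integer $N=N(\eps)\ge\log(1/\eps)$, with
$\log N/\log\eps\to0$ as $\eps\to0$, such that
$\EE_m\log D_{m,m+N}\ge2$ for all $X_0\in\cA$ and $m\ge n_0$.
\end{lemma}

\begin{proof}
Let $\tau_1<\tau_2<\dots$ be the returns from time $m$ on, and let $\nu$ be
the number of them before a given time $n>m$. Put
$y_i=\log^+(r/d(x_{\tau_i}))$, with $y_i=0$ if there is no $i$-th return.
Apply Lemma \ref{shen}(a) between consecutive returns, and Lemma
\ref{shen}(b) to the first and last pieces of the orbit. This gives
\[
\log D_{m,n}\ge\kappa(r)(n-m)-C\log\frac1r
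+(\nu-1)^+\log\bigl(c_0\Lambda(r)\bigr)-\sum_{i\le\nu}y_i .
\]
By \eqref{sub}, $\EE_my_1\lesssim\log(1/r)$. By Lemma \ref{depth}, the
expectation of $y_{i+1}$ conditioned on the cylinder of order $\tau_i$ is at
most a constant $C_3$. Hence
\[
\EE_m\sum_{2\le i\le\nu}y_i
\le\sum_{i\ge1}\EE_m\bigl(1_{\{\tau_i<n\}}y_{i+1}\bigr)
\le C_3\,\EE_m\nu\le C_3+C_3\,\EE_m(\nu-1)^+ .
\]
For small $\eps$ we have $\log(c_0\Lambda(r))\ge C_3$, and so
\[
\EE_m\log D_{m,n}\ge\kappa(r)(n-m)-C\log(1/r).
\]
Take $N=\lceil C'\log(1/\eps)/\kappa(r)\rceil$ with $C'$ large.
\end{proof}

\section{Summability}

\subsection{Perturbations}\label{s:pert}
Fix a small $\eps$ and put $\lambda=1/(8N)$. In this subsection $o(1)$
refers to $G\to F_\eps$ in $C^{q+2}$. If $\|DF_\eps^k\|\le Cb^k$, choose
$k_1$ with $2C\le e^{\lambda k_1}$. For $G$ near $F_\eps$ we have
$\|DG^k\|\le2Cb^k$ for $k\le k_1$, and hence
\begin{equation}\label{normG}
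\|DG^k\|\le2Cb^ke^{\lambda k}\qquad\text{for all }k .
\end{equation}

For $n\le2n_0+N$, the lift of $G^n$ sends the graph of any member of $\cA$
onto a graph which is $o(1)$-close in $C^{q+1}$ to its image under
$F_\eps^n$, uniformly over $\cA$. For $n=n_0$ the new graph is again in
$\cA$, by Lemma \ref{curves}. Now start from a horizontal circle and write
\[
G^n(\theta,x_0)=\bigl(t_n(\theta),X_n(t_n(\theta))\bigr).
\]
By induction, for every $n\ge n_0$ the graph of $X_n$ is the image of a
member of $\cA$ under $G^{n'}$, for some $n_0\le n'<2n_0$. By comparison with
$F_\eps^{n'}$, the function $\det DG(t,X_n(t))/(b\eps)$ satisfies
\eqref{nonflat}.

The maps $t_n\mapsto t_{n+1}$ are $o(1)$-close in $C^2$ to $t\mapsto bt$,
uniformly in $n$. So $t_n$ has distortion $1+o(1)$ on every interval whose
image has length at most $2$. The limit $h=\lim b^{-n}t_n$ exists and
satisfies $|b^nh-t_n|=o(1)$ uniformly. It is continuous and nondecreasing,
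and it is injective because the maps $t_n\mapsto t_{n+1}$ expand.

Define the cylinders of $G$ to be the preimages under $h$ of the previous
cylinders, and define $\PP_n$, $\EE_n$ accordingly. They are nested and their
lengths tend to zero. The image under $t_n$ of a cylinder of order $n$ has
endpoints $o(1)$-close to consecutive integers. Hence, if $\cU_\eps$ is small
enough, the following hold for all $G\in\cU_\eps$ and $n\ge n_0$.
\begin{enumerate}
\item[(P1)] $\PP_n(J_n<\delta\eps)\lesssim\delta^{1/q}$ for all $\delta>0$.
\item[(P2)] The oscillation of $J_n$ on a cylinder of order $n+j$ is
$\lesssim\eps(2/3)^j$.
\item[(P3)] $\EE_n\log D_{n,n+N}\ge1$.
\end{enumerate}
The first two follow from \eqref{nonflat}. For the third, truncate each
$\log J_i$ from below at a fixed level. By (P1) the level can be chosen,
independently of $G$, so that the expectation increases by at most $1/2$. The
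truncated expectation differs by $o(1)$ from the corresponding one for
$F_\eps$, which is at least $2$ by Lemma \ref{mean}.

\subsection{Expansion almost everywhere}

\begin{lemma}\label{ld}
Let $G\in\cU_\eps$, $m\ge n_0$ and $k\ge N^{20}$. Outside a set of
$\PP_m$-probability at most $C\exp(-ck^{1/10})$ we have
\[
D_{m,m+k}\ge e^{4\lambda k}
\quad\text{and}\quad
\frac{e^{\lambda k}}{J_mD_{m,m+k}}\le\frac1{k^2}.
\]
\end{lemma}

\begin{proof}
Recall that $N$ is large. Let $L=\lceil k^{1/10}\rceil$ and
$\xi_i=\max(\log J_i,\log\eps-L)$, so that $|\xi_i|\le2L$. By (P1), outside a
set of probability $Cke^{-L/q}$ we have $\xi_i=\log J_i$ for all
$m\le i<m+k$.

For $0\le p<P=\lfloor k/N\rfloor$ put
\[
Z_p=\sum_{i=m+pN}^{m+(p+1)N-1}\xi_i,\qquad
Y_p=\EE_{m+(p+L)N}Z_p-\EE_{m+pN}Z_p .
\]
By (P3), $\EE_{m+pN}Z_p\ge1$. By (P2),
\[
|Z_p-\EE_{m+(p+L)N}Z_p|\le CNe^L(2/3)^{(L-1)N}\le1/10 .
\]
Thus $Z_p\ge9/10+Y_p$. Along each residue class of $p$ modulo $L$, the $Y_p$
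are martingale differences bounded by $4NL$, and there are at most $2P/L$ of
them. If $\sum_pY_p<-P/5$, the sum over some class is below $-P/(5L)$. By the
Azuma--Hoeffding inequality this has probability at most
\[
L\exp\bigl(-ck/(NL)^3\bigr)\lesssim\exp(-ck^{1/2}).
\]
Outside the two exceptional sets,
\[
\log D_{m,m+k}\ge\frac{7P}{10}-2NL\ge\frac k{2N}=4\lambda k
\quad\text{and}\quad J_m\ge e^{-2L}.
\]
Both assertions follow, since $\lambda k\ge k^{19/20}/8$.
\end{proof}

Theorem \ref{tech}(1) follows from \eqref{normG}, Lemma \ref{ld}, the
Borel--Cantelli lemma and Fubini's theorem.

\subsection{Summable variation}
We pass from cylinders to densities by the following observation. Let
$B_n\subset M$ be Borel sets. Suppose that $\limsup_n\PP_m(B_n)\le\delta$ on
every cylinder of order $m\ge n_0$ in almost every horizontal circle. Then
$\limsup_n\int_{B_n}g\le\delta$ for every density $g$. To see this,
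approximate $g$ in $L^1$ on each circle by functions constant on cylinders,
and then apply Fatou's lemma in the vertical variable.

Let $v_{n,k}$ be the term of $V_n^\lambda$ with $i=n-k$, and let
$k_0\ge N^{20}$. On a cylinder of order $m$, Lemma \ref{ld} controls the
terms with $k\ge k_0$ and $i\ge m$. The $m$ terms with $i<m$ tend to zero
almost everywhere as $n\to\infty$, by Theorem \ref{tech}(1). So every density
$g$ satisfies
\begin{equation}\label{tail}
\limsup_n\int_{\{\sum_{k\ge k_0}v_{n,k}>2\}}g
\ \lesssim\ \sum_{k\ge k_0}\exp(-ck^{1/10}).
\end{equation}
Given $\delta$, choose $k_0$ so that the left side is at most $\delta/2$. By
(P1) there is $\delta'>0$ such that, outside a set of conditional probability
$\delta/2$, we have $J_i\ge\delta'\eps$ for $n-k_0<i<n$. There
$\sum_{k<k_0}v_{n,k}$ is bounded independently of $n$ and $G$. This proves
Theorem \ref{tech}(2).

\subsection{Uniformity in $\eps$}
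Now let $G=F_\eps$ and $V_n=V_n^0$. Let $\mu$ be an acip with density $\psi$,
and put $u(\rho)=\mu(d(x)<\rho)$.

\begin{lemma}\label{mass}
We have $u(\rho)\lesssim\rho^\beta$ for all $\rho>0$.
\end{lemma}

\begin{proof}
First let $\rho\le r$. A time $i\ge n_0$ with $d(x_i)<\rho$ is a return.
Applying Lemma \ref{depth} at the preceding return, we get, for $m\ge n_0$,
\[
\sum_{i=m}^{n-1}\PP_m(d(x_i)<\rho)
\le1+C(\rho/r)^\beta\sum_{i=m}^{n-1}\PP_m(d(x_i)<2r).
\]
Multiply by $\EE_m\psi$, integrate over $M$ and divide by $n$. Let
$n\to\infty$ and then $m\to\infty$. Since $\EE_m\psi\to\psi$ in $L^1$, we
obtain $u(\rho)\lesssim(\rho/r)^\beta u(2r)$. Put
$U=\sup_{\rho\ge r}u(\rho)\rho^{-\beta}$, which is finite. Then
\begin{equation}\label{U}
u(\rho)\lesssim U\rho^\beta\qquad\text{for all }\rho>0 .
\end{equation}

It remains to bound $U$. Let $K$ be a new large constant, and let
$r\le\rho\le\rho_1$, where $\rho_1$ is small in terms of $K$. Put
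$H=1/(K\rho)$. We split the visits to $\{d<\rho\}$ according to whether
$V_n\le H$ or $V_n>H$. The implicit constants below do not depend on $K$.

\smallskip
\emph{Visits with $V_n\le H$.}
Let $g$ and $g_n$ be as in Lemma \ref{var}, with $\eta=0$. In each fibre, a
component of $\{d<K\rho\}$ has length $\approx1/H$. On it the supremum of
$g_n$ is at most its mean plus its variation. Hence
\[
\int_{\{d<\rho\}}g_n
\lesssim\rho\int_{\{d<K\rho\}}\bigl(Hg_n+|\nabla g_n|\bigr)
\lesssim\frac1K\int_{\{d<K\rho\}}\cL^ng+\|e_n\|_1 .
\]
Letting $n\to\infty$ and then $g\to\psi$ in $L^1$ gives
\begin{equation}\label{good}
\limsup_n\mu\bigl(d(x_n)<\rho,\ V_n\le H\bigr)\lesssim u(K\rho)/K .
\end{equation}

\smallskip
\emph{Visits with $V_n>H$.}
Let $n<n'$ be consecutive visits. Put $w=V_n/H$, $w'=V_{n'}/H$ and
$y=\rho/d(x_n)>1$. We have
\[
V_{n'}=\frac{V_n+1/J_n}{D_{n,n'}}+\sum_{n<i<n'}\frac1{J_iD_{i,n'}},
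\]
and $D_{n,n'}\ge c_0\Lambda(\rho)/y$ by Lemma \ref{shen}(a). By Lemma
\ref{landing}, if $\rho_1$ is small enough,
\[
w'\le\frac{Cy(w+Ky)}{\Lambda(\rho)}+CK\zeta(\rho)
\le\frac3{10}\max(1,y/K)^2\max(1,w).
\]
Since $3/10<1/e$, this implies
\[
\log^+w'+1_{\{w'>1\}}\le\log^+w+2\log^+(y/K).
\]
Sum this along an orbit. The number of $i<n$ with $d(x_i)<\rho$ and $V_i>H$
is then at most
\[
Z+2\sum_{i<n}\log^+\frac{\rho}{Kd(x_i)},
\]
where $Z$ accounts for the first visit, is independent of $n$ and is finite
almost everywhere. We may replace $Z$ by $\min(Z,n)$. Integrating,
\begin{equation}\label{bad}
\limsup_n\frac1n\sum_{i<n}\mu\bigl(d(x_i)<\rho,\ V_i>H\bigr)
\le2\int\log^+\frac\rho{Kd}\,d\mu
=2\int_0^{\rho/K}u(t)\,\frac{dt}t .
\end{equation}

\smallskip
By the invariance of $\mu$, the estimates \eqref{good}, \eqref{bad} and
\eqref{U} give
\[
u(\rho)\le C\bigl(K^{\beta-1}+K^{-\beta}\bigr)U\rho^\beta
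\qquad\text{for }r\le\rho\le\rho_1 .
\]
Fix $K$ so that the right side is at most $U\rho^\beta/2$. Then
$U\le\max(U/2,\rho_1^{-\beta})$, and so $U\le\rho_1^{-\beta}$.
\end{proof}

We can now prove Theorem \ref{tech}(3). Given $\delta$, let
$s_k=s\,k^{-2/\beta}$, where $s>0$ is small and independent of $\eps$. By
Lemma \ref{mass} and invariance, outside a set of $\mu$-measure
$Cs^\beta\le\delta/2$ we have
\[
d(x_{n-k})\ge s_k\qquad\text{for all }1\le k\le n .
\]
Since $\log N/\log\eps\to0$, for small $\eps$ we have $s_k\ge r$ whenever
$k<N^{20}$. Also $\kappa(s_k)\ge s_k^{\beta/4}$ if $s$ is small. So Lemma
\ref{shen}(b) at scale $s_k$ gives
\[
\frac1{J_{n-k}D_{n-k,n}}\lesssim s_k^{-2}\exp\bigl(-s^{\beta/4}k^{1/2}\bigr)
\qquad\text{for }k<N^{20}.
\]
The sum of the right side over all $k\ge1$ is finite and independent of
$\eps$. The terms with $k\ge N^{20}$ are at most $v_{n,k}$, and we apply
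\eqref{tail} to them with $k_0=N^{20}$ and $g=\psi$. The right side of
\eqref{tail} tends to zero with $\eps$, because $N\ge\log(1/\eps)$. This
finishes the proof of Theorem \ref{tech}.

\subsection{Final remarks}
Lemma \ref{mass} shows that $\log|Df|$ is integrable uniformly in $\eps$. So,
in the situation of item (3) of the Main Theorem, the vertical Lyapunov
exponent of $F_\eps$ converges to the Lyapunov exponent of $f$ as
$\eps\to0$.

Two extensions are not covered. For resonant $\phi$ the separation property
(S) may fail, and our argument gives no information; when the fibre map is
quadratic and preperiodic, that case is included in \cite{HS}. Condition
$(\star)$ is used only through Lemma \ref{shen}, and we do not know whether
the Main Theorem survives if it is weakened to $|Df^n(f(c))|\to\infty$.

\begin{thebibliography}{99}

\bibitem{Alv} J. F. Alves, \emph{SRB measures for non-hyperbolic systems with
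multidimensional expansion}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{ABV} J. F. Alves, C. Bonatti and M. Viana, \emph{SRB measures for
partially hyperbolic systems whose central direction is mostly expanding},
Invent. Math. 140 (2000).

\bibitem{AV} J. F. Alves and M. Viana, \emph{Statistical stability for robust
classes of maps with non-uniform expansion}, Ergodic Theory Dynam. Systems 22
(2002).

\bibitem{ALV} V. Ara\'ujo, S. Luzzatto and M. Viana, \emph{Invariant measures
for interval maps with critical points and singularities}, Adv. Math. 221
(2009); arXiv:0805.2099.

\bibitem{AM} A. Avila and C. G. Moreira, \emph{Statistical properties of
unimodal maps: the quadratic family}, Ann. of Math. 161 (2005).

\bibitem{BV} V. Baladi and M. Viana, \emph{Strong stochastic stability and
rate of mixing for unimodal maps}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).

\bibitem{BC} M. Benedicks and L. Carleson, \emph{On iterations of $1-ax^2$ on
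$(-1,1)$}, Ann. of Math. 122 (1985).

\bibitem{BL} A. Blokh and M. Lyubich, \emph{Measurable dynamics of
$S$-unimodal maps of the interval}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem{BRSS} H. Bruin, J. Rivera-Letelier, W. Shen and S. van Strien,
\emph{Large derivatives, backward contraction and invariant densities for
interval maps}, Invent. Math. 172 (2008).

\bibitem{BST} J. Buzzi, O. Sester and M. Tsujii, \emph{Weakly expanding
skew-products of quadratic maps}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{Dol} D. Dolgopyat, \emph{On dynamics of mostly contracting
diffeomorphisms}, Comm. Math. Phys. 213 (2000).

\bibitem{Gao} R. Gao, \emph{Viana maps driven by Benedicks--Carleson maps},
Trans. Amer. Math. Soc. 374 (2021).

\bibitem{GS} R. Gao and W. Shen, \emph{Analytic skew-products of quadratic
polynomials over Misiurewicz--Thurston maps}, Discrete Contin. Dyn. Syst. 34
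(2014).

\bibitem{Gou} S. Gou\"ezel, \emph{Decay of correlations for nonuniformly
expanding systems}, Bull. Soc. Math. France 134 (2006).

\bibitem{HS} W. Huang and W. Shen, \emph{Analytic skew products of quadratic
polynomials over circle expanding maps}, Nonlinearity 26 (2013).

\bibitem{Jak} M. Jakobson, \emph{Absolutely continuous invariant measures for
one-parameter families of one-dimensional maps}, Comm. Math. Phys. 81 (1981).

\bibitem{Ji} H. Ji, \emph{Stochastic stability for weakly hyperbolic
contracting Lorenz maps}, arXiv:2604.08006.

\bibitem{Li} K. Li, \emph{Thermodynamic formalism for partially hyperbolic
endomorphisms with critical set}, arXiv:2610.34068.

\bibitem{RS} H. Ren and W. Shen, \emph{A dichotomy for the Weierstrass-type
functions}, Invent. Math. 226 (2021).

\bibitem{Sch} D. Schnellmann, \emph{Non-continuous weakly expanding
skew-products of quadratic maps with two positive Lyapunov exponents},
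Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{She} W. Shen, \emph{On stochastic stability of non-uniformly
expanding interval maps}, Proc. London Math. Soc. 107 (2013);
arXiv:1107.2537.

\bibitem{Tsu} M. Tsujii, \emph{Physical measures for partially hyperbolic
surface endomorphisms}, Acta Math. 194 (2005).

\bibitem{Via} M. Viana, \emph{Multidimensional nonhyperbolic attractors},
Publ. Math. Inst. Hautes \'Etudes Sci. 85 (1997).

\end{thebibliography}

\end{document}
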